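\documentclass{amsart}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\theoremstyle{plain}
\newtheorem{thm}[defn]{Theorem}
\newtheorem*{mthm}{Main Theorem}
\newtheorem{lem}[defn]{Lemma}
\newtheorem{prop}[defn]{Proposition}
\theoremstyle{remark}
\newtheorem{rmk}[defn]{Remark}

\renewcommand{\AA}{\mathbb A}
\newcommand{\CC}{\mathbb C}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\Qpbar}{\overline{\QQ}_p}
\newcommand{\bV}{\mathbf V}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cS}{\mathcal S}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fm}{\mathfrak m}
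\newcommand{\fq}{\mathfrak q}
\newcommand{\cyc}{\chi_{\mathrm{cyc}}}
\newcommand{\pr}{\mathrm{pr}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Frob}{Frob}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\cores}{cores}
\DeclareMathOperator{\inv}{inv}

\begin{document}

\title{Euler systems of Fourier--Jacobi cycles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For all $n\geq3$ we construct an anticyclotomic Euler system for conjugate self-dual Rankin--Selberg Galois representations of $\GL_n\times\GL_n$ of minimal weight, and for their Asai analogues. It starts from the Fourier--Jacobi cycle and depends on a uniform bound for the denominators of theta classes on unitary Shimura varieties. We deduce, for every prime $p$, that if the representation is absolutely irreducible and the class of the cycle is non-zero, then this class spans the Bloch--Kato Selmer group.
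\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Special cycles and Selmer groups}
When a self-dual motive has analytic rank one, the conjectures of Beilinson and Bloch--Kato \cite{BK} predict that its Selmer group is a line spanned by an algebraic cycle. Kolyvagin \cite{Kol} proved that a Heegner point of infinite order does span the Selmer group. For conjugate self-dual Rankin--Selberg motives over a CM field, the arithmetic Gan--Gross--Prasad conjectures name two families of cycles that should behave in the same way.

The first consists of the diagonal cycles for $\GL_n\times\GL_{n+1}$. Here the analogue of Kolyvagin's theorem was proved for admissible primes by Liu, Tian, Xiao, Zhang and Zhu \cite{LTXZZ}. Lai and Skinner \cite{LS} later extended these cycles to an Euler system, and obtained the Selmer bound from a theorem of Jetchev, Nekov\'a\v r and Skinner under a hypothesis on the Galois image.

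The second consists of Liu's Fourier--Jacobi cycles \cite{Liu}, for $\GL_n\times\GL_n$. Let $X$ be a Shimura variety for $\mathrm U(n-1,1)$ and $\alpha\colon X\to A$ a morphism to a CM abelian variety. The cycle is obtained from the image of $(\mathrm{id},\mathrm{id},\alpha)$ in $X\times X\times A$ by applying projectors. There is a twisted version, in which the Rankin--Selberg motive is replaced by an Asai motive \cite{GGP,Zha}. For $n=2$ the Rankin--Selberg motive is a triple product with a CM form, and Euler systems are available over imaginary quadratic fields \cite{ACR}. Theta classes on modular curves are also used to build Euler systems in \cite{BS}. For $n\geq3$ we know of no Euler system containing the Fourier--Jacobi cycle, and of no bound for the Selmer group in terms of it.

The obstacle is that the centre of the diagonal $\mathrm U(n)$ is central in $\mathrm U(n)\times\mathrm U(n)$. A twist by a ramified character of the determinant must therefore be compensated by a change of $\alpha$. One needs infinitely many maps to $A$ whose denominators are uniformly bounded, and these maps are only known through a transcendental construction by theta series. We prove such a bound, and use it to obtain both the Euler system and the rank one theorem.

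\subsection{The main result and its proof}
Let $F\neq\QQ$ be totally real, $E/F$ a CM quadratic extension and $n\geq3$. Let $L$ be $F\times F$ or a totally real quadratic extension of $F$. Let $\Pi$ be a conjugate self-dual cuspidal automorphic representation of $\GL_n$ over $E\otimes_FL$, cohomological for the trivial coefficients. Let $\mu$ be a Hecke character of $E$ which is conjugate-symplectic of weight one. These determine a $p$-adic representation $V_\Pi$ of $G_E$, of dimension $n^2$ and weight $-1$, over a finite extension $\Phi$ of $\QQ_p$ (Section \ref{sec:gal}). If $L=F\times F$ and $\Pi=\Pi_1\boxtimes\Pi_2$, then
\[
L(V_\Pi,s)=L(s+\tfrac12,\Pi_1\times\Pi_2\otimes\mu^{-1}).
\]
The $p$-adic Abel--Jacobi images of Fourier--Jacobi cycles in $H^1(E,V_\Pi)$ will be called \emph{Fourier--Jacobi classes} (Definition \ref{def:FJ}).

Given a finite set $S$ of rational primes, let $\cP$ be the set of primes $v$ of $F$ not above $S$ which split in $E$ and in $L$. Choose a prime $\fq\mid v$ of $E$ for each of them. For a squarefree product $\fm$ of primes in $\cP$, let $E[\fm]$ be the anticyclotomic extension of tame conductor $\fm$ defined in Section \ref{sec:not}, and let $\sigma_\fq$ be the arithmetic Frobenius. Put
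\[
P_\fq(X)=\det\bigl(1-X\Frob_\fq^{-1}\mid V_\Pi^*(1)\bigr).
\]
The following statement collects Theorem \ref{thm:ES} and Corollary \ref{cor:main}.

\begin{mthm}
Let $p$ be any prime and let $z\in H^1(E,V_\Pi)$ be a Fourier--Jacobi class.
\begin{enumerate}
\item There are a finite set $S$, a Galois-stable lattice $T\subset V_\Pi$ and Selmer classes $z_\fm\in H^1(E[\fm],T)$ such that $\cores^{E[1]}_Ez_1$ is a power of $p$ times $z$, and
\[
\cores^{E[\fm v]}_{E[\fm]}z_{\fm v}=P_\fq(\sigma_\fq^{-1})\cdot z_\fm\qquad(v\in\cP,\ v\nmid\fm).
\]
\item If $V_\Pi$ is absolutely irreducible and $z\neq0$, then $H^1_f(E,V_\Pi)=\Phi\cdot z$.
\end{enumerate}
\end{mthm}

There is no condition on $\Pi$ at $p$, and no condition on the Galois image other than irreducibility. As in \cite{LTXZZ,LS}, the hypothesis in (2) concerns the cycle class. We do not relate it to the derivative of the $L$-function, and we do not construct classes of $p$-power conductor. The proof has three steps.

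\subsubsection*{Denominators of theta classes}
Holomorphic $1$-forms on $X$ are theta series $\theta(\phi)$ attached to Schwartz functions $\phi$. We show that their periods have bounded denominators at $p$ as $\phi$ runs through the integral Schwartz functions away from $S$ (Theorem \ref{thm:int}). The $q$-expansion principle on Siegel space shows that they are bounded as algebraic differentials. They are also combinations of pullbacks of a single differential on a single CM abelian variety. Hence their complex periods are proportional to their $p$-adic periods in the sense of Fontaine, with a constant independent of $\phi$, and the latter periods are bounded.

\subsubsection*{Norm relations}
We use the method of Loeffler--Skinner--Zerbes \cite{LSZ}, in the form found in Hsu--Jin--Sakamoto \cite{HJS}: by multiplicity one, it suffices to find a test vector on which a local zeta integral is constant. In our case the multiplicity one theorem is due to Sun \cite{Sun}, and the zeta integral is that of \cite{JPSS}.

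\subsubsection*{The Selmer group}
We take no Kolyvagin derivatives. We choose primes $v$ at which $P_\fq(1)$ has bounded valuation, so that a bounded multiple of $z$ is a norm from $E[v]$. A norm lies in the radical of the height pairing attached to $E[v]/E$, a principle familiar from Mazur--Tate \cite{MT} and Bertolini--Darmon \cite{BD}. We compute this height on a mixed extension, as in \cite{Nek}, and regard it as a function of $\Frob_\fq$. Its quadratic part cannot vanish if there is a Selmer class independent of $z$.

\subsection{Organization}
Sections \ref{sec:not} and \ref{sec:coh} fix notation and recall what we need about theta classes and Galois representations. Section \ref{sec:int} proves the integrality theorem. Section \ref{sec:map} constructs the equivariant map which produces our cohomology classes, and Section \ref{sec:loc} contains the local computation. The Euler system is defined in Section \ref{sec:ES}. Section \ref{sec:sel}, which uses only Galois cohomology, bounds the Selmer group.

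\section{General Notations}\label{sec:not}
\begin{itemize}
\item We fix an isomorphism $\CC\cong\Qpbar$ and regard $R=\overline\ZZ_p$ as a subring of $\CC$. The field $\Phi$, with ring of integers $\cO$, is enlarged when necessary. \'Etale cohomology over number fields is continuous cohomology. Cohomology with coefficients in $R$ or $\Qpbar$ is obtained from that with coefficients in $\cO$ by extension of scalars.

\item We fix $\overline E\subset\CC$. Let $c\in G_F$ be complex conjugation and put $g^c=cgc$. For a representation $V$ of $G_E$ we write $V^c$ for its conjugate and $V^\vee=V^*(1)$. The representation $\QQ_p(1)$ has weight $-2$. A \emph{Selmer class} is a class which lies in $H^1_f$ after inverting $p$.

\item Let $\bV$ be a hermitian space of dimension $n$ over $E$, of signature $(n-1,1)$ at the given real place of $F$ and definite at the others. Put $H=\Res_{F/\QQ}\mathrm U(\bV)$ and $G=\Res_{L/\QQ}\mathrm U(\bV\otimes_FL)$, so that $H\subset G$. We fix neat open compact subgroups $K\subset G(\AA_f)$ and $U_0\subset K\cap H(\AA_f)$.

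\item The set $S$ contains $2$ and $p$. It is taken so large that all our data are unramified outside $S$ and that $H(\AA_f)=H(\QQ)H(\QQ_S)U_0$. For $v\in\cP$ the choice of $\fq$ identifies $H(F_v)\subset G(F_v)$ with the diagonal in $\GL_n(F_v)^2$. We write $\cO_v$, $\varpi$ and $q$ for the ring of integers, a uniformizer and the size of the residue field.

\item Let $\AA^1_f$ be the group of finite id\`eles of $E$ of norm one to $F$, and $E^1=E\cap\AA_f^1$. Put $C_1=\det U_0$, and let $C_\fm$ be its subgroup of elements congruent to $1$ modulo $\fm$. By class field theory and the map $a\mapsto a/a^c$, the group $\Delta_\fm=E^1\backslash\AA_f^1/C_\fm$ is the Galois group of an abelian extension $E[\fm]/E$. Conjugation by $c$ acts on it by inversion.
\end{itemize}

\section{Cohomology and theta classes}\label{sec:coh}

\subsection{Shimura varieties}
Let $X_U$ and $Y_K$ be the Shimura varieties of $H$ and $G$ of neat levels $U$ and $K$. As $F\neq\QQ$, they are smooth and projective over $E$, of dimensions $n-1$ and $2n-2$. A bar denotes base change to $\overline E$. We have $X_U(\CC)=H(\QQ)\backslash\cD\times H(\AA_f)/U$, where $\cD$ is a complex ball. Right translation by $h$ is denoted $r_h$.

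If $\det U\subset C_\fm$, the determinant defines a morphism $d\colon X_U\to\Spec E[\fm]$. Replacing $\bV$ by its conjugate if necessary, we normalize the reciprocity law so that
\begin{equation}\label{eq:rec}
d\circ r_h=\Spec(\sigma_\fq^{\val\det h})\circ d\qquad(h\in H(F_v),\ v\in\cP,\ v\nmid\fm).
\end{equation}

\subsection{Theta classes}\label{sec:theta}
Let $\delta\in E^\times$ satisfy $\delta^c=-\delta$, and put $\mathsf g=n[F:\QQ]$. A symplectic basis of $(\bV,\mathrm{Tr}_{E/\QQ}\,\delta\langle\ ,\ \rangle)$ gives an embedding $H\subset\Sp_{2\mathsf g}$ and a map $j$ from $\cD$ to the Siegel space of degree $\mathsf g$. We choose the sign of $\delta$ so that $j$ is holomorphic. Let $\mu$ be a Hecke character of $E$ extending the quadratic character of $E/F$. We take it to be $(z/|z|)^{\pm1}$ at each infinite place, with the signs for which the forms defined below descend to $X_U$. Then $\mu$ splits the metaplectic group over $H$, and gives a Weil representation $\omega$ of $H(\AA_f)$ on the Schwartz space $\cS=\cS(\AA_f^{\mathsf g})$.

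Write $\cS=\cS_S\otimes\cS^S$ and let $\phi^0\in\cS^S$ be the standard vector. The module $\cS^S_R$ of $R$-valued functions is the $R$-span of the translates of $\phi^0$ by the Heisenberg group. It is therefore stable under $\Sp_{2\mathsf g}(\widehat\ZZ^S)$, and does not depend on the choice of an unramified Schr\"odinger model. At $v\in\cP$ we use the model $\cS(F_v^n)$, in which $\phi_v^0=\ch(\cO_v^n)$ and
\begin{equation}\label{eq:weil}
(\omega(h)\phi)(x)=\mu_\fq(\det h)\,|\det h|^{1/2}\phi(xh).
\end{equation}

For $\phi\in\cS$ consider the $\CC^{\mathsf g}$-valued theta series on Siegel space
\[
\Theta_\phi(Z)=\sum_{x\in\QQ^{\mathsf g}}\phi(x)\,x\,e^{\pi i\,xZx^t}.
\]
It has weight $\cE\otimes(\det\cE)^{1/2}$, where $\cE$ is the Hodge bundle. The action of $E$ splits $j^*\cE$ into a bundle $\cE_+$ of rank $n-1$, a line bundle $\cL$, and flat bundles coming from the definite places. Equivariantly for $\mathrm{SU}(\bV)(F\otimes\RR)$ we have $\det j^*\cE\cong\cL^2$ and $\Omega^1_\cD\cong\cE_+\otimes\cL$. So the $\cE_+$-component of $j^*\Theta_\phi$ is a holomorphic $1$-form $\vartheta(\phi)$ on $\cD$; compare \cite{Shi}. In particular
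\begin{equation}\label{eq:beta}
\vartheta(\phi)^2=\beta(j^*\Theta_\phi^2),\qquad\beta\colon j^*(\Sym^2\cE\otimes\det\cE)\to\Sym^2\Omega^1_\cD,
\end{equation}
where $\beta$ is an equivariant holomorphic map of bundles which does not depend on $\phi$. If $U$ fixes $\phi$, then $(x,h)\mapsto\vartheta(\omega(h)\phi)(x)$ is a holomorphic $1$-form $\theta(\phi)$ on $X_U(\CC)$. It is a finite sum of theta lifts of characters of $\mathrm U(1)$, and the map $\theta$ is $H(\AA_f)$-equivariant. We also regard $\theta(\phi)$ as a class in $H^1(X_U(\CC),\CC)=H^1(\overline X_U,\Qpbar)$.

\begin{thm}[Liu]\label{thm:liu}\hfill
\begin{enumerate}
\item As $\delta$, $\mu$ and $\phi$ vary, the forms $\theta(\phi)$ span $H^0(X_U(\CC),\Omega^1)$.
\item For fixed $\delta$ and $\mu$, the group $G_E$ acts on the classes $\theta(\phi)$ by the character $\xi$ with $\xi(\Frob_\fq^{-1})=\mu_\fq(\varpi)q^{1/2}$.
\item For fixed $\delta$ and $\mu$, there are an abelian variety $A/\CC$ with complex multiplication by a field, and an eigenform $\eta\in H^0(A,\Omega^1)$, with the following property. On each component of each $X_U(\CC)$, every $\theta(\phi)$ is a linear combination of pullbacks of $\eta$ under morphisms to $A$.
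\end{enumerate}
\end{thm}
\begin{proof}
See \cite[Proposition 4.13, Theorems 4.15 and 4.18]{Liu}. The exponent of $\mu$ in (2) is tied to the normalization \eqref{eq:rec}, as one sees by multiplying $\theta(\phi)$ by a character of $\Delta_\fm$.
\end{proof}

Composing $\CC\cong\Qpbar$ with complex conjugation exchanges the $p$-adic classes of types $(1,0)$ and $(0,1)$, so nothing is lost by considering only holomorphic forms. From now on $\delta$ and $\mu$ are fixed.

\subsection{Galois representations}\label{sec:gal}
Let $\rho_\Pi$ be the semisimple Galois representation of $\Pi$, normalized to have weight $n-1$. Let $W_\Pi$ be the $(n-1)$-st Tate twist of its tensor induction from $E\otimes_FL$ to $E$. When $L$ is a field we allow either of the two Asai representations. Put $V_\Pi=W_\Pi\otimes\xi^{-1}$. For $v\in\cP$ the component $\Pi_\fq$ is an irreducible unramified principal series of $\GL_n(F_v)^2$. If $(a_i)$ and $(b_j)$ are its Satake parameters, then
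\begin{equation}\label{eq:P}
P_\fq(X)=\prod_{i,j}\bigl(1-a_i^{-1}b_j^{-1}\mu_\fq(\varpi)q^{-1/2}X\bigr).
\end{equation}

The representation $V_\Pi$ is semisimple and de Rham, and $V_\Pi^c\cong V_\Pi^\vee$. By \cite{Car1,Car2} its Weil--Deligne representations are pure of weight $-1$ at all finite places. Over any finite extension of $E$, its local $H^1$ therefore vanishes away from $p$, and $H^1_f=H^1_g$ above $p$. The character $\det W_\Pi$ has Hodge--Tate weight zero, while $\xi$ has different weights at conjugate embeddings of $E$. Hence
\begin{equation}\label{eq:nsd}
V_\Pi^c\not\cong V_\Pi.
\end{equation}

\section{Integrality of theta classes}\label{sec:int}

\subsection{Periods of differentials of CM type}
We identify complex varieties with varieties over $\Qpbar$. Let $k/\QQ_p$ be a finite extension over which $A$, its endomorphisms and $\eta$ are defined, and over which $A$ has good reduction.

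\begin{lem}\label{lem:period}
There is an integer $e$, depending only on $A$, $\eta$ and $k$, with the following property. Let $k'/k$ be finite and unramified, and let $\cC$ be a proper semistable curve over $\cO_{k'}$ with smooth connected geometric generic fibre $C$. Let $\theta\in H^0(C,\Omega^1)$ be a linear combination of pullbacks of $\eta$ which extends to a section of the dualizing sheaf of $\cC\otimes R$. Then $p^e\int_\gamma\theta\in R$ for all $\gamma\in H_1(C(\CC),\ZZ)$.
\end{lem}
\begin{proof}
Let $I$ be the inertia group of $k$ and put $\Omega_R=\Omega^1_{R/\cO_k}=\Omega^1_{R/\cO_{k'}}$. By \cite[Th\'eor\`eme 1]{Fon}, the Tate module $T_p\Omega_R$ is a lattice in $\CC_p(1)$. For a smooth commutative group scheme $\mathcal G$ over $\cO_{k'}$, an element $x=(x_i)$ of $T_p(\mathcal G(R))$ and an invariant differential $\nu$ on $\mathcal G$, put
\[
\langle x,\nu\rangle=(x_i^*\nu)_i\in T_p\Omega_R.
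\]
This pairing is bilinear, functorial and $I$-equivariant. We extend it linearly in $\nu$ to $\Qpbar$.

Let $f_A\colon T_pA\to\Qpbar$ be the $\ZZ_p$-linear extension of $\gamma\mapsto\int_\gamma\eta$. By \cite[Th\'eor\`eme 2]{Fon} the map $\langle\,\cdot\,,\eta\rangle$ is non-zero. Both maps transform under the CM field by the character by which it acts on $\eta$, and $H_1(A(\CC),\QQ)$ is a line over that field. Hence $f_A=\kappa\langle\,\cdot\,,\eta\rangle$ for some $\kappa\in\CC_p(-1)$. The group $I$ commutes with the complex multiplication, so $f_A(gx)=\chi(g)f_A(x)$ for a character $\chi$ of $I$. Since $\CC_p(1)^I=0$, there is $g_0\in I$ with $\chi(g_0)\neq1$.

Let $J$ be the Jacobian of $C$ and $\cJ=\mathrm{Pic}^0_{\cC/\cO_{k'}}$ the identity component of its N\'eron model. Regard $\theta$ as an invariant differential on $J$. By duality on $\cC$, the hypothesis says that it extends to $\cJ\otimes R$. Write $\theta=\sum c_i\alpha_i^*\eta$ with $\alpha_i\in\Hom(J,A)$ and $c_i\in\Qpbar$. The action of $I$ on $\Hom(J,A)$ has finite image. It is also unipotent, as one sees on $\ell$-adic Tate modules for $\ell\neq p$, because $J$ and $A$ are semistable. So it is trivial, and after an unramified extension of $k'$ the $\alpha_i$ extend to $\cJ$.

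The $\ZZ_p$-linear extension $f\colon T_pJ\to\Qpbar$ of $\gamma\mapsto\int_\gamma\theta$ is $\sum c_i\,f_A\circ\alpha_i$. It follows that $f(g_0x)=\chi(g_0)f(x)$ for all $x\in T_pJ$, and that
\[
f(x)=\kappa\langle x,\theta\rangle\in\kappa\cdot T_p\Omega_R\qquad\text{for }x\in T_p(\cJ(R)).
\]
By Raynaud's uniformization, inertia acts trivially on $T_pJ/T_p(\cJ(R))$; see \cite[Expos\'e IX]{SGA7}. Applying the last display to $(g_0-1)x$, we find that $f$ takes values in $(\chi(g_0)-1)^{-1}\kappa\cdot T_p\Omega_R$. This bounded set does not depend on $\cC$ or $\theta$.
\end{proof}

\subsection{Values of theta series}
For $x\in\cD$, the abelian variety with period matrix $j(x)$ has good reduction over $R$. Indeed, the character group of the toric part of its reduction spans an $E$-vector space. If this space were non-zero, every embedding of $E$ would occur in the Lie algebra, which is impossible at a definite place. Thus the fibre of $j^*\cE$ at $x$ contains a canonical $R$-lattice.

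\begin{lem}\label{lem:point}
Fix $\phi_S\in\cS_S$. There is an integer $e$ such that $p^e\Theta_\phi^2(j(x))$ is integral for all $x\in\cD$ and all $\phi\in\phi_S\otimes\cS^S_R$.
\end{lem}
\begin{proof}
The form $\Theta_\phi^2$ has finitely many conjugates under $\Sp_{2\mathsf g}(\ZZ)$. Up to roots of unity they have the form $\Theta_{\phi'}^2$ with $\phi'\in\phi'_S\otimes\cS_R^S$, where $\phi'_S$ lies in a finite set depending only on $\phi_S$. Their Fourier coefficients are therefore integral after multiplication by a fixed power $p^e$.

The $i$-th elementary symmetric function of the conjugates of $p^e\Theta^2_\phi$ is a Siegel modular form of level one and weight $\Sym^{2i}\cE\otimes(\det\cE)^i$, with Fourier coefficients in $R$. The moduli stack of principally polarized abelian varieties is smooth over $\ZZ$ with geometrically irreducible fibres. By the $q$-expansion principle \cite[Chapter V]{FC}, the form is a section over $R$, and so its value at a point of good reduction is integral. Hence $p^e\Theta_\phi^2(j(x))$ is integral over the symmetric algebra of the canonical lattice. That algebra is a polynomial ring over $R$, so it is integrally closed.
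\end{proof}

\subsection{The integrality theorem}
\begin{thm}\label{thm:int}
Let $\phi_S\in\cS_S$ be fixed by $U_{0,S}$. There is an integer $e$ such that
\[
p^e\theta(\phi)\in H^1(\overline X_U,R)
\]
for every $\phi\in\phi_S\otimes\cS_R^S$ and every open subgroup $U=U_{0,S}U^S$ of $U_0$ fixing $\phi$.
\end{thm}
\begin{proof}
Choose representatives $h_i\in H(\QQ_S)$ for $H(\QQ)\backslash H(\AA_f)/U_0$. Each component of $X_U(\CC)$ has the form $\Gamma_h\backslash\cD$, where $h\in h_iU_0^S$ and $\Gamma_h=H(\QQ)\cap hUh^{-1}$. On it, $\theta(\phi)$ is the form $\vartheta=\vartheta(\omega(h)\phi)$, and $\omega(h)\phi\in\omega(h_i)\phi_S\otimes\cS_R^S$. It suffices to bound the periods of $\vartheta$ for each of the finitely many $i$.

Let $\Gamma$ be the intersection of $H(\QQ)\cap h_iU_0h_i^{-1}$ with a principal congruence subgroup of $\Sp_{2\mathsf g}(\ZZ)$, of fixed level $N_0\geq3$ prime to $p$. By neatness, $\Gamma$ is contained in $\mathrm{SU}(\bV)$. The index of $\Gamma'=\Gamma\cap\Gamma_h$ in $\Gamma_h$ is bounded independently of $U$ and $h$, so we need only bound the periods along $\Gamma'$. Note that $\Gamma'$ contains the principal congruence subgroup of $\Gamma$ of some level $N'$ prime to $S$.

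By the Lefschetz theorem there is a smooth connected projective curve $C_0\subset\Gamma\backslash\cD$ whose fundamental group surjects onto $\Gamma$. After enlarging $k$, choose a semistable model $\cC_0$ over $\cO_k$ on which $j$ extends to a morphism to the minimal compactification of the Siegel moduli scheme of level $N_0$. Every point of $C_0$ has good reduction, so the image avoids the boundary. We obtain an abelian scheme over $\cC_0$, and with it an extension of $j^*\cE$. A fixed power of $p$ times the map $\beta|_{C_0}$ of \eqref{eq:beta} extends to a map over $\cC_0$ with values in the square of the dualizing sheaf. None of these choices depends on $\phi$, $U$ or $h$.

Let $C$ be the inverse image of $C_0$ in $\Gamma'\backslash\cD$. It is connected, and its fundamental group surjects onto $\Gamma'$. The cover $C\to C_0$ is dominated by a component of the cover which trivializes the $N'$-torsion of the abelian scheme. Since $p\nmid N'$, it extends to a finite \'etale cover of $\cC_0\otimes R$. Such covers are determined by their special fibres, so this one descends to a cover $\cC\to\cC_0\otimes\cO_{k'}$ with $k'/k$ unramified. Then $\cC$ is semistable, and its dualizing sheaf is pulled back from $\cC_0$.

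By \eqref{eq:beta} and Lemma \ref{lem:point}, a fixed power of $p$ times $\vartheta|_C$ is integral at every $R$-point of $\cC$. As the special fibre is reduced, it is a section of the dualizing sheaf over $R$. By Theorem \ref{thm:liu}(3) we may apply Lemma \ref{lem:period}, which gives the required bound.
\end{proof}

\section{The Fourier--Jacobi map}\label{sec:map}

\subsection{Lifting to absolute cohomology}
Fix $\phi_S$ as in Theorem \ref{thm:int}. For $\phi\in\cS^S$ we now write $\theta(\phi)$ for $\theta(\phi_S\otimes\phi)$. All levels $U$ have component $U_{0,S}$ at $S$.

We may assume that a place $v_0$ above $S$ is inert in $E$ and that all the data, including $\phi_S$, are unramified there. The standard vector at $v_0$ generates an infinite-dimensional irreducible unramified representation. So there is a spherical Hecke operator $t$ at $v_0$ which has degree zero and fixes $\phi_S$. It annihilates $H^0(\overline X_U,\Qpbar)$ for all $U$, because $\det U_{0,v_0}=\det H(F_{v_0})$.

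Put $\Lambda=R(\xi^{-1})$ and consider the Hochschild--Serre sequence
\[
H^1(E,H^0(\overline X_U,\Lambda))\to H^1(X_U,\Lambda)\to H^1(\overline X_U,\Lambda)^{G_E}\to H^2(E,H^0(\overline X_U,\Lambda)).
\]
After inverting $p$, the class $\theta(\phi)=t\theta(\phi)$ lies in the third term by Theorem \ref{thm:liu}(2), and has a lift $y$ to the second. The class $\tilde\theta(\phi)=ty$ does not depend on $y$. Hence $\tilde\theta$ is linear, compatible with pullback, and $H(\AA_f^S)$-equivariant. A fixed power of $p$ times $t$ is integral. Theorem \ref{thm:int} therefore gives a fixed $e$ such that
\begin{equation}\label{eq:lift}
p^e\tilde\theta(\phi)\text{ comes from }H^1(X_U,\Lambda)\quad\text{whenever }\phi\in\cS^S_R\text{ is fixed by }U\subset U_0.
\end{equation}

\subsection{Pushforward}
We fix two further pieces of data. The first is a Hecke operator $t_G$ of level $K$ which annihilates $H^{2n-1}(\overline Y_K,\Phi)$. The second is a $G_E$-equivariant map
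\[
\pr\colon H^{2n-2}(\overline Y_K,\Phi(n-1))\to W_\Pi
\]
which transforms under the spherical Hecke algebra at almost all $v\in\cP$ by the character of $\Pi_\fq$. Enlarging $S$, we assume that $t_G$ is supported at $S$ and that the condition on $\pr$ holds at all $v\in\cP$.

Let $g\in G(\AA_f^S)$ and $\phi\in\cS^S$. Choose $U\subset gKg^{-1}$ fixing $\phi$, with $\det U\subset C_\fm$, and let $i_g\colon X_U\to Y_K$ be the map $[x,h]\mapsto[x,hg]$. The Gysin map of $(i_g,d)\colon X_U\to Y_K\otimes_EE[\fm]$ sends $\tilde\theta(\phi)$ to a class of degree $2n-1$. After applying $t_G$ this class is geometrically trivial, so it defines an element of $H^1(E[\fm],H^{2n-2}(\overline Y_K,\Lambda(n-1)))[1/p]$. With $\Vol(U_0)=1$, put
\[
Z_\fm(\ch(gK^S),\phi)=\Vol(U)\cdot\pr\bigl(t_G\,(i_g,d)_*\tilde\theta(\phi)\bigr).
\]
This is independent of $U$, since $X_{U'}\to X_U$ has degree $[U:U']$. We obtain a bilinear map
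\[
Z_\fm\colon C_c(G(\AA_f^S)/K^S)\times\cS^S\to H^1(E[\fm],V_\Pi)\otimes_\Phi\Qpbar.
\]

\begin{defn}\label{def:FJ}
A \emph{Fourier--Jacobi class} is a class $z=\cores^{E[1]}_EZ_1(\ch(K^S),\phi^0)$, for any choice of the data above. We enlarge $\Phi$ so that $z\in H^1(E,V_\Pi)$.
\end{defn}

The proof of (4) below identifies $z$ with an Abel--Jacobi image of graphs of Albanese maps. For $L=F\times F$ these are the cycles of \cite{Liu}.

\begin{prop}\label{prop:Z}
Let $v\in\cP$ with $v\nmid\fm$.
\begin{enumerate}
\item We have $\cores^{E[\fm v]}_{E[\fm]}\circ Z_{\fm v}=Z_\fm$.
\item For $h\in H(F_v)$ we have $Z_\fm(hf,\omega(h)\phi)=\sigma_\fq^{\val\det h}Z_\fm(f,\phi)$.
\item As a function of $f_v\in C_c(G(F_v)/K_v)$, the map $Z_\fm$ factors through the surjection onto the contragredient $\Pi_\fq^\vee$ which sends $\ch(K_v)$ to a spherical vector.
\item The values of $Z_\fm$ are Selmer classes.
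\end{enumerate}
\end{prop}
\begin{proof}
Part (1) is the functoriality of Gysin maps. Part (2) follows from \eqref{eq:rec} and the identities $i_{hg}=i_g\circ r_h$ and $\tilde\theta(\omega(h)\phi)=r_h^*\tilde\theta(\phi)$.

For (3), right convolution of $f_v$ with a double coset corresponds to the transposed Hecke operator on $Y_K$. Hence $Z_\fm$ factors through the largest quotient $\mathcal M$ of $C_c(G(F_v)/K_v)$ on which the spherical Hecke algebra acts by the character of $\Pi_\fq^\vee$. By the Bernstein presentation, the Iwahori invariants of $C_c(G(F_v)/K_v)$ are free of rank $(n!)^2$ over this algebra. The Iwahori invariants of the principal series $\Pi_\fq^\vee$ have dimension $(n!)^2$ as well. The kernel of $\mathcal M\to\Pi_\fq^\vee$ thus has no Iwahori invariants. It lies in the Iwahori block, so it is zero \cite{Bor}.

For (4), it suffices by Section \ref{sec:gal} to show that the classes lie in $H^1_g$ above $p$, and this can be checked over a finite extension. So we may assume that each component $X^\circ$ of $X_U$ is geometrically connected and has an Albanese map $X^\circ\to B$. Put $b=\dim B$. The multiplications on $B$ cut out $H^1(X^\circ,V_pB)$ as a summand of $H^{2b}(X^\circ\times B,\QQ_p(b))$. Up to sign, the component of the graph of the Albanese map in this summand lifts the tautological element of $H^1(\overline X{}^\circ,V_pB)$. The class $\theta(\phi)$ is a Galois-equivariant map $V_pB\to\Qpbar(\xi^{-1})$, and applying it to this component gives a lift $y$. Since $\tilde\theta(\phi)=ty$, the values of $Z_\fm$ are linear combinations of images of Abel--Jacobi classes of cycles on the varieties $Y_K\times B$. These lie in $H^1_g$ by \cite[Theorem B]{NN}.
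\end{proof}

\section{The local computation}\label{sec:loc}
Fix $v\in\cP$. Let $\psi_v$ be a character of $F_v$ of conductor $\cO_v$, let $N\subset\GL_n(F_v)$ be the upper unipotent subgroup, and let $e_j$ be the $j$-th standard row vector. For Whittaker functions $W$ and $W'$, relative to $\psi_v$ and $\psi_v^{-1}$, define the Laurent series
\[
I(W\otimes W',\phi;X)=\int_{N\backslash\GL_n(F_v)}W(h)W'(h)\,\phi(e_nh)\,X^{\val\det h}\,dh.
\]
The measure gives volume one to the image of $\GL_n(\cO_v)$. Let $W_0\otimes W_0'$ be the spherical vector in the Whittaker model of $\Pi_\fq^\vee$, with $W_0(1)=W_0'(1)=1$. Put $d_v=\prod_{i=1}^n(q^i-1)$. The vector below is a variant of those of Howe and Rodier.

\begin{prop}\label{prop:test}
There are $R$-valued functions $f_v\in C_c(G(F_v)/K_v)$ and $\phi_v\in\cS(F_v^n)$ such that
\[
I\bigl(d_vf_v\cdot(W_0\otimes W_0'),\phi_v;X\bigr)=1.
\]
\end{prop}
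\begin{proof}
For $j<n$ and a column vector $x\in F_v^j$, let $u_j(x)\in N$ have $x$ above the diagonal in column $j+1$, and no other entries off the diagonal. Embed $\GL_j$ in the upper left corner. Let $\epsilon_j$ be the average of the operators $\psi_v(-x_j)u_j(x)$ over $x\in\varpi^{-m_j}\cO_v^j$. Since $W(hu_j(x))=\psi_v(e_jhx)W(h)$ for $h\in\GL_j(F_v)$, we have
\begin{equation}\label{eq:cut}
(\epsilon_jW)(h)=W(h)\cdot\ch(e_j+\varpi^{m_j}\cO_v^j)(e_jh)\qquad(h\in\GL_j(F_v)).
\end{equation}
Put $f^{(0)}=\ch(\GL_n(\cO_v))$ and $f^{(j)}=\epsilon_jf^{(j-1)}$. Here $m_1,\dots,m_n\geq1$ are chosen successively so that $f^{(j-1)}$ is fixed by the principal congruence subgroup of level $\varpi^{m_j}$. As $v\nmid p$, these functions take values in $R$. Let $W_j=f^{(j)}\cdot W_0$ and $\phi_v=\ch(e_n+\varpi^{m_n}\cO_v^n)$.

Let $B_j\subset\GL_j(\cO_v)$ be the set of lower triangular matrices whose $i$-th row is congruent to $e_i$ modulo $\varpi^{m_i}$ for every $i$. We claim that, for $1\leq j\leq n$, the function
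\[
h\mapsto W_{j-1}(h)\cdot\ch(e_j+\varpi^{m_j}\cO_v^j)(e_jh)
\]
on $\GL_j(F_v)$ is supported in $NB_j$ and equals $1$ on $B_j$. This is clear for $j=1$. In general, an element $h$ with $e_jh\equiv e_j$ modulo $\varpi^{m_j}$ can be written $u_{j-1}(y)h'b$. Here $h'\in\GL_{j-1}(F_v)$, and $b$ is the identity matrix with its $j$-th row replaced by $e_jh$. The element $b$ fixes $W_{j-1}$. The claim follows by induction, applying \eqref{eq:cut} to $W_{j-1}(h')$.

For $j=n$ the claim shows that $I(W_{n-1}\otimes W_0',\phi_v;X)$ is the volume of $N(\cO_v)B_n$ in $\GL_n(\cO_v)$. If all the $m_i$ were $1$, this set would be the pro-unipotent Iwahori subgroup, which has index $d_v$. By the Iwahori decomposition the volume is therefore $d_v^{-1}q^{-r}$, where $r=\sum_ii(m_i-1)$. Take $f_v=q^rf^{(n-1)}\otimes f^{(0)}$.
\end{proof}

\begin{thm}\label{thm:loc}
Let $x\in\CC^\times$, and let $\ell$ be a linear form on $\Pi_\fq^\vee\otimes\cS(F_v^n)$ such that $\ell(hw,\omega(h)\phi)=x^{-\val\det h}\ell(w,\phi)$ for all $h\in H(F_v)$. Then, for $w_0=W_0\otimes W_0'$,
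\[
\ell(d_vf_v\cdot w_0,\phi_v)=P_\fq(x)\,\ell(w_0,\phi_v^0).
\]
\end{thm}
\begin{proof}
The space of such forms has dimension at most one \cite[Theorem B]{Sun}. By \cite{JPSS} and the unramified computation of \cite{JS}, the product of $I(w,\phi;X)$ with $\prod_{i,j}(1-a_i^{-1}b_j^{-1}X)$ is a Laurent polynomial, and equals $1$ at $(w_0,\phi_v^0)$. By \eqref{eq:weil}, its value at $X=\mu_\fq(\varpi)q^{-1/2}x$ is a non-zero form of the required type. For this form the identity follows from Proposition \ref{prop:test} and \eqref{eq:P}.
\end{proof}

\section{The Euler system}\label{sec:ES}

\begin{defn}
Let $(f_\fm,\phi_\fm)$ have components $(d_vf_v,\phi_v)$ at the primes $v\mid\fm$, and the standard components at the other places outside $S$. Put $z'_\fm=Z_\fm(f_\fm,\phi_\fm)$.
\end{defn}

\begin{thm}\label{thm:ES}
Let $T\subset V_\Pi$ be a Galois-stable lattice. There are an integer $e$ and Selmer classes $z_\fm\in H^1(E[\fm],T)$ such that $\cores^{E[1]}_Ez_1=p^ez$ in $H^1(E,V_\Pi)$, and
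\[
\cores^{E[\fm v]}_{E[\fm]}z_{\fm v}=P_\fq(\sigma_\fq^{-1})\,z_\fm\qquad(v\in\cP,\ v\nmid\fm).
\]
\end{thm}
\begin{proof}
By Proposition \ref{prop:Z}(1), the corestriction of $z'_{\fm v}$ is $Z_\fm(f_{\fm v},\phi_{\fm v})$. These test data differ from $(f_\fm,\phi_\fm)$ only at $v$. Compose $Z_\fm$ with a linear form on its target on which $\sigma_\fq^{-1}$ acts by a scalar $x$. By Proposition \ref{prop:Z}(2) and (3), Theorem \ref{thm:loc} applies to the result. Such linear forms separate points, so the classes $z'_\fm$ satisfy the norm relations.

To compute $z'_\fm$ we may use a level $U\subset U_0$ which agrees with $U_0$ away from $\fm$ and is a deep principal congruence subgroup at each $v\mid\fm$. Then $\Vol(U)\prod_{v\mid\fm}d_v$ is a $p$-adic unit. The functions $f_v$ and $\phi_v$ take values in $R$. Fixed multiples of $t_G$ and $\pr$ are integral, and the former can be chosen to annihilate $H^{2n-1}(\overline Y_K,\cO)$. By \eqref{eq:lift} there is therefore an $e$, independent of $\fm$, such that $p^ez'_\fm$ comes from $H^1(E[\fm],T)\otimes_\cO R$.

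As $\Phi$ is discretely valued, the Hahn--Banach theorem gives an $\cO$-linear retraction $R\to\cO$. Applying it, we obtain classes $z_\fm\in H^1(E[\fm],T)$. They are Selmer classes by Proposition \ref{prop:Z}(4), and they satisfy the relations modulo torsion.

It remains to bound the torsion, which is a quotient of $H^0(E[\fm],V_\Pi/T)$. Let $E[\infty]$ be the union of the $E[\fm]$. The group $\Gal(E[\infty]/E[1])$ is topologically generated by inertia groups at which $V_\Pi$ is unramified. Hence $H^0(E[\infty],V_\Pi)=H^0(E[1],V_\Pi)$, and this is zero by purity. So $H^0(E[\infty],V_\Pi/T)$ is finite, and multiplying all the classes by its order makes the relations exact.
\end{proof}

\section{The Selmer group}\label{sec:sel}
In this section $V_0$ is any semisimple de Rham representation of $G_E$ over $\Phi$ which is unramified and pure of weight $-1$ outside $S$. We take an absolutely irreducible summand $V$ such that $V^c\cong V^\vee$ and $V^c\not\cong V$, and a Galois-stable lattice $T\subset V$.

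\begin{thm}\label{thm:sel}
Let $z\in H^1(E,T)$ be a Selmer class which is not torsion. Suppose that for every $v\in\cP$ there is a Selmer class $z_v\in H^1(E[v],T)$ with
\[
\cores^{E[v]}_Ez_v=\det(1-\Frob_\fq^{-1}\mid V_0^\vee)\cdot z.
\]
Then $H^1_f(E,V)=\Phi\cdot z$.
\end{thm}

By purity, classes with coefficients in $T$ are automatically unramified outside $S$.

\subsection{Galois groups}
Let $M$ be the field generated by $E$ and $L$. Let $M_m$ be obtained from $M$ by adjoining all $p^m$-th roots of all $S$-units of $E$. Let $\Omega\subset G_E$ be the subgroup fixing every $M_m$, and let $\Omega_1\subset\Omega$ be the kernel of its action on $V_1=V_0\oplus V_0^c$. Both groups are normal in $G_F$. Let $\fg$ be the Lie algebra of the image of $G_E$ acting on $V_1\oplus\QQ_p(1)$. It is reductive, since this representation is semisimple.

\begin{lem}\label{lem:gal}\hfill
\begin{enumerate}
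\item The restriction $H^1(E,V_1)\to\Hom(\Omega_1,V_1)$ is injective.
\item Some $\sigma\in\Omega$ has no eigenvalue $\pm1$ on $V_1$.
\end{enumerate}
\end{lem}
\begin{proof}
(1) Let $\Omega_2$ be the kernel of $G_M$ on $V_1\oplus\QQ_p(1)$. The $\fg$-module $V_1$ is semisimple and, by purity, has no invariants. So $H^1(\fg,V_1)=0$ by \cite{HS}, and $H^1(G_E/\Omega_2,V_1)=0$ by \cite{Laz}. By Kummer theory $\Omega_2/\Omega_1$ embeds in a sum of copies of $\ZZ_p(1)$. For weight reasons it has no non-zero $G_E$-equivariant map to $V_1$. Now use inflation and restriction.

(2) Let $\fg_0\subset\fg$ be the kernel of $d\cyc$. The quotient of $\fg_0$ by the Lie algebra of the image of $\Omega$ has weight $-2$ by Kummer theory. It also has weight $0$, being a subquotient of $\mathrm{End}(V_1)$. So it is zero. It thus suffices to find $X\in\fg_0$ which is invertible on $V_1$, for we can then take $\sigma$ with image $\exp(p^iX)$, with $i$ large.

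Suppose there is none. By Sen's theorem \cite{Sen}, $\fg\otimes\CC_p$ contains a semisimple element $X_0$ with integer eigenvalues on $V_1$ and $d\cyc(X_0)=1$. Let $\mathfrak t$ be a Cartan subalgebra containing it. The product of the weights of $\mathfrak t$ on $V_1$ vanishes on the kernel of $d\cyc$. So one of these weights is $a\cdot d\cyc$, and evaluation at $X_0$ shows that $a\in\ZZ$. The invariant polynomial $\det(X-a\,d\cyc(X)\mid V_1)$ vanishes on $\mathfrak t$, hence on $\fg$. Evaluating it at the logarithm of a power of a Frobenius element, we find an eigenvalue of weight $-2a$ on $V_1$. This is impossible, as $V_1$ has weight $-1$.
\end{proof}

\subsection{A reciprocity law}
Let $s\in H^1_f(E,V^\vee)$. After scaling, it is the class of an extension
\[
0\to\cO(1)\to B\to T\to0
\]
unramified outside $S$. The obstruction to lifting $z$ to $B$ is $s\cup z$. It is locally trivial, because the local conditions $H^1_f$ are orthogonal \cite{BK}. It is therefore torsion in $H^2(G_{E,S},\cO(1))$, by the finiteness of the class group. After multiplying $z$ and all the $z_v$ by a power of $p$, we can choose a cocycle $y\colon G_{E,S}\to B$ whose image in $T$ represents $z$. We write $z$ for this cocycle too.

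Let $\sigma\in\Omega$ have no eigenvalue $1$ on $V_1$. Then $B[1/p]=\Phi(1)\oplus(\sigma-1)B[1/p]$. We define $h(\sigma)\in\Phi(1)$ to be the first component of $y(\sigma)$.

\begin{prop}\label{prop:rec}
For every such $\sigma$ we have $h(\sigma)+h(\sigma^c)=0$.
\end{prop}
\begin{proof}
Fix $m\geq1$, and let a subscript $m$ on a module denote reduction modulo $p^m$. By Chebotarev's theorem there are $v\in\cP$ and a Frobenius element $\varphi$ at a prime $u\mid v$ of $E$ which agrees with $\sigma$ on any prescribed finite Galois extension of $F$. We take this extension to contain $M_m$ and to trivialize, modulo $p^m$, the module $B$, the cocycle $y$ and a lattice in $V_1$. Then $\varphi^c$ is a Frobenius element at $u^c$ which agrees with $\sigma^c$. The scalar $P=\det(1-\Frob_\fq^{-1}\mid V_0^\vee)$ is congruent modulo $p^m$ to $\det(1-\sigma\mid V_0)$ or to $\det(1-\sigma^c\mid V_0)$. So its valuation is bounded for large $m$.

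\smallskip\noindent\emph{A character of $\Delta_v$.}
Let $\Delta_v'$ and $\Delta_1'$ be the quotients of $\Delta_v$ and $\Delta_1$ by the id\`eles supported at $S$, and let $n_0=|\Delta_1'|$. The kernel of $\Delta_v'\to\Delta_1'$ is the quotient of $(\cO_E/u)^\times$ by the $S$-units of norm one. It surjects onto $\ZZ/p^m$, because $v$ splits in $M_m$. Precomposing with the $n_0$-th power map gives a character $\psi\colon\Delta_v\to\ZZ/p^m$. It is trivial on the decomposition groups above $S$, satisfies $\psi(g^c)=-\psi(g)$, and maps the inertia group at $u$ onto $n_0\ZZ/p^m$.

On that inertia group, $\psi$ is the composite of the tame character with a homomorphism $\psi_u\colon\ZZ/p^m(1)\to\ZZ/p^m$. Conjugation by $c$ changes the sign of both $\psi$ and the tame character. Hence $\psi_{u^c}=\psi_u$.

\smallskip\noindent\emph{A class in the Brauer group.}
Let $\mathsf D=\cO_m[\epsilon]/(\epsilon^2)$, on which $g\in G_E$ acts as $1+\psi(g)\epsilon$. Shapiro's lemma and the map $\cO[\Delta_v]\to\mathsf D$ turn $z_v$ into a class in $H^1(E,T\otimes\mathsf D)$ lifting $Pz$. Represent it by a cocycle $\tilde z$ whose reduction is exactly $Pz$. We have an exact sequence
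\[
0\to\epsilon\,\cO_m(1)\to B\otimes\mathsf D\to B_m\times_{T_m}(T\otimes\mathsf D)\to0.
\]
The pair $x=(Py,\tilde z)$ is a cocycle with values in the last term. Let $b\in H^2(E,\cO_m(1))$ be its image under the connecting map. The local invariants of $b$ add up to zero. They vanish outside $S$ and $v$, where everything is unramified.

At a place above $S$ the character $\psi$ is trivial. Locally we can then write $\tilde z=Pz+\epsilon z'$, and $b=\pm s\cup z'$. The class of $z'$ is the image of $z_v$ under the $\cO$-linear extension $\cO[\Delta_v]\to\cO_m$ of $\psi$. This map lifts to a map $\cO[\Delta_v]\to\cO$ which is invariant under the decomposition group. So $z'$ lifts to a local Selmer class with coefficients in $T$, and $s\cup z'=0$. We conclude that
\begin{equation}\label{eq:two}
\inv_ub+\inv_{u^c}b=0.
\end{equation}

\smallskip\noindent\emph{The invariant at $u$.}
Put $D=\det(\varphi-1\mid T)$. Let $t_0\in T$ be the image of $z(\varphi)$ under the adjugate of $\varphi-1$, so that $(\varphi-1)t_0=Dz(\varphi)$. Lift it to $\tilde t_0\in B$ by a fixed $\cO$-linear section, and put
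\[
\lambda=Dy(\varphi)-(\varphi-1)\tilde t_0\in\cO(1).
\]
The same formulas with $\sigma$ in place of $\varphi$ give $\det(\sigma-1\mid T)\,h(\sigma)$. So $\lambda$ is congruent to this element modulo $p^m$.

On the decomposition group at $u$, subtract from $Dx$ the coboundary of the image of $P\tilde t_0\otimes1$. The result takes values in $\cO_m(1)\oplus\epsilon T_m$. Its first component is $P[\lambda]$, where $[\lambda]$ is the unramified homomorphism with $\varphi\mapsto\lambda$. The class of its second component is killed by $D^2$. Indeed, since $q\equiv1$ modulo $p^m$, the unramified part of $H^1(E_u,T_m)$ and the quotient by it are the cokernel and the kernel of $\varphi-1$ on $T_m$. The inverse image of $\cO_m(1)$ in $B\otimes\mathsf D$ is $\mathsf D(1)$, whose connecting map is cup product with $\psi$. Local class field theory now gives
\[
D^3\inv_ub=\pm D^2P\,\inv_u(\psi\cup[\lambda])=\pm D^2P\,\psi_u(\lambda),
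\]
with a sign which does not depend on $u$.

Let $D'$ and $\lambda'$ be the corresponding quantities at $u^c$. From \eqref{eq:two} and $\psi_{u^c}=\psi_u$ we get
\[
n_0\,P\,(DD')^2\,(D'\lambda+D\lambda')\equiv0\pmod{p^m}.
\]
The valuations of $n_0$, $P$, $D$ and $D'$ stay bounded as $m\to\infty$. The proposition follows.
\end{proof}

\subsection{The rank one theorem}
\begin{proof}[Proof of Theorem \ref{thm:sel}]
Fix an isomorphism $V^c\cong V^\vee$. Conjugation by $c$ then identifies $H^1_f(E,V)$ with $H^1_f(E,V^\vee)$; let $z^c$ be the image of $z$. Suppose that some $s\in H^1_f(E,V^\vee)$ is not a multiple of $z^c$, and form $B$, $y$ and $h$ as above.

Choose a linear splitting $B[1/p]=\Phi(1)\oplus V$. An element $g\in\Omega$ acts by $(a,x)\mapsto(a+s(g)x,gx)$ with $s(g)\in\Hom(V,\Phi(1))$. On $\Omega_1$, the map $g\mapsto s(g)$ is the restriction of the class $s$, up to sign. Writing $y=(w,z)$, we have
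\[
h(\sigma)=w(\sigma)-s(\sigma)(\sigma-1)^{-1}z(\sigma).
\]
Take $\sigma$ as in Lemma \ref{lem:gal}(2). For $\nu\in\Omega_1$ and $i\geq0$, the cocycle relations give
\begin{gather*}
z(\sigma\nu^i)=z(\sigma)+i\,\sigma z(\nu),\qquad s(\sigma\nu^i)=s(\sigma)+i\,s(\nu),\\
w(\sigma\nu^i)=w(\sigma)+i\,w(\nu)+i\,s(\sigma)z(\nu)+\tbinom i2s(\nu)z(\nu).
\end{gather*}
So $h(\sigma\nu^i)$ is a polynomial in $i$, and its coefficient of $i^2$ is $-\frac12s(\nu)\,\mathsf C(\sigma)\,z(\nu)$. Here $\mathsf C(\sigma)=(\sigma+1)(\sigma-1)^{-1}$ is an automorphism of $V$. Applying Proposition \ref{prop:rec} to all the elements $\sigma\nu^i$, we obtain
\begin{equation}\label{eq:quad}
s(\nu)\,\mathsf C(\sigma)\,z(\nu)+s(\nu^c)\,\mathsf C(\sigma^c)\,z(\nu^c)=0\qquad(\nu\in\Omega_1).
\end{equation}

Consider the $G_E$-equivariant homomorphism
\[
\Omega_1\to V^{\oplus2}\oplus(V^\vee)^{\oplus2},\qquad\nu\mapsto\bigl(z(\nu),s(\nu^c);\,s(\nu),z(\nu^c)\bigr),
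\]
and let $\cN$ be the $\Phi$-span of its image. Equation \eqref{eq:quad} says that a certain quadratic form vanishes on the image. The image is a group, so the associated bilinear form vanishes on $\cN\times\cN$.

By Lemma \ref{lem:gal}(1), the restrictions of $s$ and $z^c$ to $\Omega_1$ are linearly independent. As $V^\vee$ is absolutely irreducible, $\cN$ surjects onto $(V^\vee)^{\oplus2}$. As $V\not\cong V^\vee$, it contains this summand. Pairing $(0,0;x,0)$ with the image of $\nu$, we find that $x\,\mathsf C(\sigma)z(\nu)=0$ for all $x\in V^\vee$. Hence $z$ vanishes on $\Omega_1$, which contradicts Lemma \ref{lem:gal}(1).
\end{proof}

\begin{cor}\label{cor:main}
Let $V$ be an absolutely irreducible summand of $V_\Pi$ with $V^c\cong V^\vee$ and $V^c\not\cong V$. If the projection of a Fourier--Jacobi class to $H^1(E,V)$ is non-zero, then it spans $H^1_f(E,V)$. This applies to $V=V_\Pi$ whenever $V_\Pi$ is absolutely irreducible.
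\end{cor}
\begin{proof}
Theorem \ref{thm:ES} gives $\cores^{E[v]}_Ez_v=P_\fq(1)\cdot\cores^{E[1]}_Ez_1$ for all $v\in\cP$. Project to $V$ and apply Theorem \ref{thm:sel} with $V_0=V_\Pi$. The last assertion follows from \eqref{eq:nsd}.
\end{proof}

\end{document}
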